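\documentclass[12pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sur}{Sur}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\len}{len}
\newcommand{\Z}{\mathbb Z}
\newcommand{\p}{\mathfrak p}

\begin{document}
\title{A counting proof of the linear arithmetic fundamental lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}
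\maketitle

\begin{abstract}
We prove the linear arithmetic fundamental lemma for the unit element of the Hecke algebra of $GL_{2n}$, for every $n$ and every non-archimedean local field. It states that the intersection number of two CM cycles in Lubin--Tate space is the derivative of an orbital integral. We also prove, for the unit element, the biquadratic fundamental lemma and the biquadratic arithmetic fundamental lemma conjectured by Howard and Li. The proofs are local. We count lattices with endomorphisms in two ways, and combine the result with Q.~Li's formula for the intersection number.
\end{abstract}

\section{Introduction}

An arithmetic fundamental lemma predicts that the intersection number of two cycles in a deformation space of formal groups is the derivative of a signed count of lattices. The version for unitary groups is due to W.~Zhang \cite{Z1,Z2}. This paper concerns the version for general linear groups, which was formulated in \cite{Li1} and extended in \cite{HL,LM}.

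Let $F$ be a non-archimedean local field with ring of integers $O$. Let $E_1/F$ be the unramified quadratic extension, and let $E_2/F$ be any separable quadratic field extension. Suppose that the maximal orders of $E_1$ and $E_2$ both act on a formal $O$-module of dimension one and height $2n$. Each action determines a cycle $Z_i$ of middle dimension in the Lubin--Tate deformation space. For example, if $n=1$ and $E_2=E_1$, then by Gross \cite{Gr} the length of $Z_1\cap Z_2$ is
\[
\frac{m+1}{2}=\frac{d}{du}\,(1+u+\cdots+u^m)\Big|_{u=-1},
\]
where the odd number $m$ measures how close the two actions are.

For general $n$, the two actions determine a monic polynomial $f\in O[w]$ of degree $n$, and the geometric series is replaced by
\[
\Omega_f(u)=\sum_{(J_0,J_1)}u^{\ell(J_1/J_0)}.
\]
The sum is over pairs of $w$-stable lattices $yJ_1\subset J_0\subset J_1$ in $L=F[w]/(f)$, up to translation. The element $y$ and the other terms are defined in Section~\ref{sec:prelim}. There is a second count $N_f$, of the lattices in $F^{2n}$ which are stable under a pair of actions of the two maximal orders with the same invariant $f$. Both counts are orbital integrals of the unit element of the spherical Hecke algebra. Our main theorems are the following.

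\begin{thma}
For every regular polynomial $f$, we have $N_f=\Omega_f(-1)$.
\end{thma}

\begin{thmb}
Suppose that the pair of actions on the formal module has a regular invariant $f$. Then $L$ is a field, and if $d_L$ is its residue degree over $F$, we have
\[
d_L\cdot\len(Z_1\cap Z_2)=\Omega_f'(-1).
\]
\end{thmb}

For $E_2=E_1$, Theorem A is the fundamental lemma of Guo \cite{Guo}, of which we get a new proof, and Theorem B is the linear arithmetic fundamental lemma. For ramified $E_2$, both statements were conjectured by Howard and Li \cite{HL}. To our knowledge, Theorem B and the ramified case of Theorem A were previously known in full only for $n=1$ \cite{Gr,HL} and $n=2$ \cite{Li2,Li3}. Li and Mihatsch \cite{LM} have reduced the conjecture for the other isogeny classes to the basic class treated here. The conjectures also have versions for arbitrary spherical Hecke functions, and we do not prove those.

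The method resembles a proof of the formula for the nabla operator in \cite{CM}, which builds on \cite{Me}. There, parabolic bundles with an endomorphism are counted in two ways. Sorting by the spectral data of the endomorphism gives the quantity of interest, while sorting by the underlying bundle turns the count into linear algebra. Here we count lattices with endomorphisms together with a map to a fixed torsion module. The first count is an integral of a resultant against orbital integrals, and the second is a sum over the lattices containing a fixed one. Two devices from \cite{CM} appear here: a variable $t$ recording the degree of a lattice, and the symmetry of the Hall--Littlewood polynomials that count flags. Our rotation operator on chains of lattices also has an analogue there.

The linear algebra is a moment computation of the kind used for the Cohen--Lenstra heuristics \cite{FW,Wo}. An induction through integrals of resultants also appears in Anderson's proof of the Selberg integral \cite{An}. Apart from standard facts, the only result we use without proof is the intersection formula of \cite{Li1,HL}, recalled in Theorem~\ref{thm:li}.

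\section{Preliminary definitions and notations}
\label{sec:prelim}

Let $\varpi$ be a uniformizer of $O$, let $\kappa=O/\varpi$ have $q$ elements, and put
\[
Q=q^{-1},\qquad (Q)_j=(1-Q)(1-Q^2)\cdots(1-Q^j).
\]
We write $\ell(M)$ for the length of $M$ over $O$, and $M[a]$ for the kernel of $a$ on $M$. The absolute value on $F$ satisfies $|\varpi|=Q$.

\subsection{Pairs of quadratic algebras}

Let $E_0=F\times F$. Write $O_i$ for the maximal order of $E_i$, and use a bar for conjugation. Choose generators $O_1=O[\zeta_1]$ and $O_2=O[\beta_2]$, and put
\[
\omega=\zeta_1\otimes\beta_2+\bar\zeta_1\otimes\bar\beta_2,\qquad E_3=F[\omega]\subset E_1\otimes E_2 .
\]
Since $\zeta_1-\bar\zeta_1$ is a unit, $O_1[\omega]$ is the maximal order $O_1\otimes O_2$, and therefore $O_3=O[\omega]$. The quadratic algebra $E_3$ is split if $E_2$ is unramified, and is a ramified field otherwise. In both cases all residue fields of $O_3$ are equal to $\kappa$. Let $D$ be the characteristic polynomial of $\omega$.

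We treat two situations in parallel:
\[
\begin{array}{ll}
\text{the \emph{inert side}:}&(A,K,\zeta,\beta)=(O_1,O_2,\zeta_1,\beta_2),\\
\text{the \emph{split side}:}&(A,K,\zeta,\beta)=(O_0,O_3,(1,0),\omega).
\end{array}
\]
Let $B$ be the free product of the $O$-algebras $A$ and $K$, so that a $B$-module is an $O$-module with two actions, which need not commute. Following \cite{HL}, put
\[
w=\zeta\beta+\bar\beta\bar\zeta,\qquad z=\zeta\beta-\beta\zeta,\qquad y=D(w).
\]
A direct calculation shows that $w$ is central, and that
\begin{equation}\label{eq:relations}
z\lambda=\bar\lambda z\quad(\lambda\in A),\qquad z^2=y,\qquad (\zeta-\bar\zeta)\beta=w-(\beta+\bar\beta)\bar\zeta+z .
\end{equation}
Thus $B=A[w]\oplus A[w]z$. After extending scalars from $O$ to $O_1$, the data $(A,K,w)$ on the two sides become isomorphic.

\subsection{Lattices and orbital integrals}

\begin{defn}
A \emph{lattice} of rank $k$ is a $B$-module $\Lambda$ which is free of rank $k$ over both $A$ and $K$. Its \emph{invariant} $P=P_\Lambda$ is the characteristic polynomial of $w$ over $A$. A monic polynomial $P\in O[w]$ is \emph{regular} if it is separable and prime to $D$. We put $m(P)=\val\Res(P,D)$.
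\end{defn}

The invariant has coefficients in $O$. This follows from \eqref{eq:relations} when $z$ is injective, and by density in general. From $z^2=y$ we get $\ell(\Lambda/z\Lambda)=m(P_\Lambda)$.

Let $f$ be regular of degree $n$, and put
\[
R=O[w]/(f),\qquad L=F[w]/(f).
\]
Let $\Gamma\subset L^\times$ be the group generated by a uniformizer of each field factor. The ring $B\otimes_{O[w]}L$ is a quaternion algebra over $L$. Lattices with invariant $f$ exist exactly when this algebra is split. They are then the full $B$-lattices in its standard module $V$, which has dimension $2n$ over $F$, and there are finitely many of them modulo $\Gamma$. The algebra is always split on the split side. On the inert side it is split if and only if $m(f')$ is even for each irreducible factor $f'$ of $f$, since this is the condition for $y$ to be a norm from $L\otimes E_1$.

On the split side we have $\Lambda=\Lambda_0\oplus\Lambda_1$, and $z$ exchanges the summands. A lattice in $V$ is then the same thing as a pair of $R$-lattices
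\[
yJ_1\subset J_0\subset J_1\subset L,
\]
where $z:J_0\to J_1$ is the inclusion and $z:J_1\to J_0$ is multiplication by $y$. We call $J_0=J_1=R$ the \emph{standard} lattice. Define
\[
\epsilon(\Lambda)=(-1)^{\ell(\Lambda_1/z\Lambda_0)}
\]
on the split side, and $\epsilon(\Lambda)=1$ on the inert side.

\begin{defn}
Let $N_f$ be the number of $\Gamma$-orbits of lattices in $V$ on the inert side, or zero if $V$ does not exist. On the split side, let
\[
\Omega_f(u)=\sum_{\Lambda\subset V\bmod\Gamma}u^{\ell(\Lambda_1/z\Lambda_0)} .
\]
\end{defn}

For a finite $O_3$-module $N$, put
\[
H_N(u)=\sum_{N'\subset N}u^{\ell(N')}.
\]
This is a modified Hall--Littlewood polynomial, or a product of two, evaluated in the variables $1,u$. By duality we may replace $\ell(N')$ by $\ell(N/N')$ in the sum. In particular,
\begin{equation}\label{eq:odd}
H_N(-1)=0\quad\text{if $\ell(N)$ is odd.}
\end{equation}
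Since $O[w]/(y)=O_3$, we have
\begin{equation}\label{eq:omega}
\Omega_f(u)=\sum_{J\bmod\Gamma}H_{J/yJ}(u),\qquad \ell(J/yJ)=m(f),
\end{equation}
where $J$ runs over the $R$-lattices in $L$.

If $f$ is irreducible, we may count modulo any $\gamma\in L^\times$ with $v_L(\gamma)>0$, where $v_L$ is the normalized valuation of $L$. For an $L^\times$-invariant function $\varphi$ on lattices,
\begin{equation}\label{eq:domain}
\sum_{\Lambda\bmod\gamma^{\Z}}\varphi(\Lambda)=v_L(\gamma)\sum_{\Lambda\bmod\Gamma}\varphi(\Lambda),
\end{equation}
because the sum over the lattices of a given index is finite and is periodic in the index.

\subsection{The measure on lattices}

Let $G_k$ be the set of $O$-linear isomorphisms $g:A^k\to K^k$. Each $g$ makes $K^k$ into a lattice of rank $k$. Give $\Hom_O(A^k,K^k)$, $M_k(A)$ and $M_k(K)$ their additive Haar measures of mass one, and define a measure on $G_k$ by
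\[
d\nu_k=\frac{dg}{\vol GL_k(A)\,\vol GL_k(K)} .
\]
Its total mass is
\[
c_k=\frac{|GL_{2k}(\kappa)|}{|GL_k(A/\varpi)|\,|GL_k(K/\varpi)|},
\]
which has a positive limit $c_\infty$ as $k\to\infty$. We write $\int\varphi(\Lambda)\,d\nu_k$ for the integral of a function of the isomorphism class of the lattice.

\subsection{Examples}

Take $E_2=E_1$, and choose the generators so that $D(0)=0$. Then $y$ is a unit times $w$ in the following examples.

\begin{example}
If $f=w-c$ with $\val c=m>0$, then $\Omega_f(u)=1+u+\cdots+u^m$. For even $m$ we have $\Omega_f(-1)=1=N_f$. For odd $m$, Theorem B is the formula of Gross.
\end{example}

\begin{example}
Let $q$ be odd and $f=w^2-\varpi^3$. Modulo $\Gamma$, the $R$-lattices are the maximal order of $L$ and $q$ translates of $R$. The modules $J/yJ$ are $O/\varpi^2\oplus O/\varpi$ and $O/\varpi^3$ respectively, so
\[
\Omega_f(u)=1+(q+1)u+(q+1)u^2+u^3+q(1+u+u^2+u^3).
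\]
The intersection number is $\Omega_f'(-1)=q+2$.
\end{example}

\section{Motivation}

We explain how Theorems A and B arise from Lubin--Tate space, and recall the formula which turns Theorem B into a counting problem.

\subsection{CM cycles and orbital integrals}

Let $\mathbb X$ be the formal $O$-module of dimension one and height $2n$ over $\bar\kappa$. Its endomorphism ring is the maximal order of a central division algebra of invariant $1/2n$. Its deformation space $\mathcal M$ is formally smooth of relative dimension $2n-1$ over the completion $\breve O$ of the maximal unramified extension of $O$. Given embeddings $O_i\to\End(\mathbb X)$ for $i=1,2$, let $Z_i\subset\mathcal M$ be the locus where the action of $O_i$ deforms. It has dimension $n$. Lengths of subschemes of $\mathcal M$ are taken over $\breve O$.

The two embeddings define a map $B\to\End(\mathbb X)$. The invariant $f$ of the pair is the monic square root of the reduced characteristic polynomial of $w$. If $f$ is regular, then $L=F[w]$ is a field and $B\otimes_{O[w]}L$ is a division algebra. Hence $f$ is irreducible and $m(f)$ is odd.

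The orbital integrals of \cite{Guo,HL} are taken over the product of the centralizers of $A$ and $K$ in $GL_{2n}(F)$. For the unit element, a pair of group elements contributes exactly when the two corresponding translates of $O^{2n}$ coincide, that is, when they define a lattice in our sense. On the inert side this gives $N_f$. On the split side the integral is twisted by $|\cdot|^s$ and by a quadratic character, which record $\ell(\Lambda_1/z\Lambda_0)$ and its parity. Up to the transfer factor and the normalization of $s$, the result is $\Omega_f(-q^{s})$. The fundamental lemma concerns its value at $s=0$, and the arithmetic fundamental lemma concerns its derivative.

The factor $d_L$ in Theorem B reflects a choice of normalization. If the intersection is taken in the whole Rapoport--Zink space modulo $\Gamma$, as in \cite{LM}, then it meets $d_L$ copies of $\mathcal M$, and the identity says that its length is $\Omega_f'(-1)$.

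\subsection{The intersection formula}

\begin{thm}[{\cite{Li1,HL}}]\label{thm:li}
If the pair of embeddings has a regular invariant $f$, then $Z_1\cap Z_2$ has finite length, and
\[
\len(Z_1\cap Z_2)=\int|\Res(f,P_\Lambda)|^{-1}\,d\nu_n,
\]
where the integral is taken on the inert side.
\end{thm}

\begin{rem}
In the references, the right side is written as $c_n$ times an integral over $GL_{2n}(O)$ against the Haar measure of mass one. The resultant there is formed with $(w-\bar\omega)/(\omega-\bar\omega)$ in place of $w$, and there is a factor $|\Disc E_1\Disc E_2|^{-n^2/2}$. These two changes cancel, since $|\omega-\bar\omega|^2=|\Disc E_2|$.
\end{rem}

We will use the same integral in other ranks. When $\deg f$ is allowed to differ from the rank, it relates the lattices with invariant $f$ to those with simpler invariants, and this is the source of the induction proving Theorem A.

\section{The fundamental lemma}

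\subsection{Counting in two ways}

We begin by writing the inverse of a resultant as a number of maps.

\begin{prop}\label{prop:res}
On either side, let $W\subset V$ be a lattice with regular invariant $f$. Let $\Lambda$ be any lattice with $\Res(f,P_\Lambda)\neq0$. Then
\[
|\Res(f,P_\Lambda)|^{-1}=\#\Hom_B(\Lambda,V/W)=\sum_{W\subset W'\subset V}\#\Sur_B(\Lambda,W'/W),
\]
where the sum is over lattices $W'$.
\end{prop}

\begin{proof}
The second equality sorts maps by their image. For the first, let $k$ and $n$ be the ranks of $\Lambda$ and $W$, and consider the difference map
\[
\delta:\Hom_A(\Lambda,W)\oplus\Hom_K(\Lambda,W)\longrightarrow\Hom_O(\Lambda,W)
\]
between free $O$-modules of rank $4kn$. The group $\Hom_B(\Lambda,V/W)$ is the kernel of $\delta\otimes F/O$, so it has $|\det\delta|^{-1}$ elements.

We may compare the valuations of $\det\delta$ and of the resultant after extending scalars to $O_1$, so we may assume that we are on the split side. Replacing $W$ by a sublattice of colength $l$ changes both the source and the target of $\delta$ by colength $2kl$. We may therefore assume that $W$ is standard. In that case a $B$-linear map $\xi$ is determined by its component $\xi_1:\Lambda_1\to L/R$, through $\xi_0=\xi_1z$, and $\xi_1$ may be any $O[w]$-linear map. Since $L/R\cong\Hom_O(R,F/O)$, the number of these is
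\[
\#\bigl(\Lambda_1/f(w)\Lambda_1\bigr)=|\Res(f,P_\Lambda)|^{-1}.\qedhere
\]
\end{proof}

\begin{cor}\label{cor:product}
If $f=f'f''$ is regular, then
\[
N_f=|\Res(f',f'')|^{-1}N_{f'}N_{f''},\qquad
\Omega_f=|\Res(f',f'')|^{-1}\,\Omega_{f'}\Omega_{f''}.
\]
\end{cor}

\begin{proof}
Write $V=V'\oplus V''$. Send a lattice to its intersection $\Lambda'$ with $V'$ and its projection $\Lambda''$ to $V''$. The fiber of this map is $\Hom_B(\Lambda'',V'/\Lambda')$, and $\ell(\Lambda_1/z\Lambda_0)$ is additive.
\end{proof}

Our first way of counting sorts lattices by their invariant. It is a Weyl integration formula, in which we only need to know that the Jacobian is the same on the two sides.

\begin{lem}\label{lem:weyl}
There is a positive function $c(P)$ on regular polynomials of degree $k$, the same for both sides, such that
\[
\int\varphi(\Lambda)\,d\nu_k=\int c(P)\Bigl(\sum_{\Lambda\subset V_P\bmod\Gamma}\varphi(\Lambda)\Bigr)dP
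\]
for every integrable $\varphi$. Here $V_P$ is the standard module for $P$, and the sum is zero if it does not exist.
\end{lem}

\begin{proof}
Regard $G=G_k$ and $H=GL_k(A)\times GL_k(K)$ as smooth schemes over $O$, and let $\pi:G\to\mathbb A^k$ be the invariant. The locus in $G(O)$ where the invariant is not regular has measure zero.

Over a field splitting $A$, the regular locus of $G/GL_k(K)$ is the space of pairs consisting of an endomorphism $w$ of $\Lambda_1$ with regular characteristic polynomial and an isomorphism $z:\Lambda_0\to\Lambda_1$. So $\pi$ is smooth on the regular locus, and its fiber over $P$ is a single geometric $H$-orbit with stabilizer the torus $T_P=(F[w]/P)^\times$. By Hilbert's Theorem 90, the rational points of a fiber form at most one $H(F)$-orbit.

Let $\omega_G$ and $\omega_H$ be invariant top forms which are generators over $O$, and fix an invariant relative top form $\omega_T$ on the family of tori. Then
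\[
\omega_G=j(P)\,\pi^*(dP)\wedge(\omega_H/\omega_T)
\]
for a nowhere vanishing function $j$. Integration along the fibers gives the formula, with
\[
c(P)=|j(P)|/\vol(T_P(F)/\Gamma).
\]
The data $(G,H,\pi,T)$ on the two sides become isomorphic over $O_1$. So the two functions $j$ differ by a unit, and they have the same absolute value.
\end{proof}

Our second way of counting sorts by the underlying module, on which the two actions impose independent conditions. For a finite $B$-module $M$, define its \emph{moment}
\[
w_k(M)=\int\#\Sur_B(\Lambda,M)\,d\nu_k .
\]

\begin{lem}\label{lem:moments}
The moments are bounded independently of $k$ and $M$, and $w_k(M)\to c_\infty$ as $k\to\infty$ for each $M$.
\end{lem}

\begin{proof}
Let $s_A$, $s_K$ and $s_O$ be the probabilities that a random linear map from $A^k$, $K^k$ and $O^{2k}$ to $M$ is surjective. A $B$-linear surjection is a pair consisting of an $A$-linear surjection $\xi_A:A^k\to M$ and a $K$-linear surjection $\xi_K:K^k\to M$ with $\xi_Kg=\xi_A$. Since $GL_{2k}(O)$ acts transitively on the $O$-linear surjections, this equation holds with probability $1/(|M|^{2k}s_O)$. Hence
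\[
w_k(M)=c_k\,s_As_K/s_O
\]
if $s_O\neq0$, and $w_k(M)=0$ otherwise. All three probabilities tend to one, and $s_O\geq\prod_{i\geq1}(1-Q^i)$ whenever it is nonzero.
\end{proof}

\subsection{Proof of Theorem A}

The ring $C=B/zB=A\otimes O_3$ is a finite product of discrete valuation rings. For a finite $C$-module $N$, put
\[
\chi(N)=T^{\ell(N)}\ \text{ on the inert side},\qquad
\chi(N)=(-1)^{\ell(N_1)}T^{\ell(N)}\ \text{ on the split side}.
\]
This is multiplicative in short exact sequences, and $\chi(\Lambda/z\Lambda)=\epsilon(\Lambda)T^{m(P_\Lambda)}$. The main step is the following proposition.

\begin{prop}\label{prop:limit}
On each side there is a power series $\Pi(T)$ with $\Pi(0)\neq0$, such that for every finite $B$-module $M$ we have, coefficientwise in $T$,
\[
\lim_{k\to\infty}\int\chi(\Lambda/z\Lambda)\,\#\Sur_B(\Lambda,M)\,d\nu_k=\Pi(T)\,\chi(M/zM).
\]
\end{prop}

Let us first deduce the theorem.

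\begin{proof}[Proof of Theorem A]
We use induction on $m=m(f)$, for all degrees at once. By Corollary~\ref{cor:product} we may assume that $f$ is irreducible.

If $m$ is odd, then $N_f=0$, and $\Omega_f(-1)=0$ by \eqref{eq:odd} and \eqref{eq:omega}. If $m=0$, then $y$ is a unit of $R$, and hence a norm from $R\otimes O_1$. On the inert side we may then rescale $z$ to a semilinear involution. By Galois descent, both sides count the $R$-lattices in $L$ modulo $\Gamma$.

Now let $m$ be even and positive. Choose a lattice $W\subset V$ on each side, taking the standard one on the split side. Let $\mathcal D$ be the set of lattices $W'$ which contain $W$ but do not contain $z^{-1}W$. The element $z$ acts on lattices, since $zB=Bz$. On the split side it is the rotation $(J_0,J_1)\mapsto(yJ_1,J_0)$. As $z^2=y$ has positive valuation in $L$, the set $\mathcal D$ is a fundamental domain for $z^{\Z}$. In particular it is finite.

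For $W'\supset W$ and $M=W'/W$, we have
\[
\ell(M/zM)=\ell(M[z])=\ell\bigl((W'\cap z^{-1}W)/W\bigr).
\]
So $\ell(M/zM)<m$ exactly when $W'\in\mathcal D$. Define
\[
S(T)=\sum_{W'\in\mathcal D}\chi(M/zM),
\]
which is a polynomial of degree less than $m$. If $m(P_\Lambda)<m$, then $\Res(f,P_\Lambda)\neq0$, and only the lattices $W'\in\mathcal D$ contribute in Proposition~\ref{prop:res}. Proposition~\ref{prop:limit} therefore gives, modulo $T^m$,
\begin{align*}
\lim_{k\to\infty}\int_{m(P_\Lambda)<m}\epsilon(\Lambda)\,T^{m(P_\Lambda)}\,d\nu_k&\equiv\Pi(T),\\
\lim_{k\to\infty}\int_{m(P_\Lambda)<m}\epsilon(\Lambda)\,T^{m(P_\Lambda)}\,|\Res(f,P_\Lambda)|^{-1}\,d\nu_k&\equiv\Pi(T)S(T).
\end{align*}
By Lemma~\ref{lem:weyl} and the induction hypothesis, each of these integrals has the same value on the two sides. Since $\Pi(0)\neq0$, the two polynomials $S(T)$ are equal.

It remains to set $T=1$. On the split side $W_1=zW_0$, so that $M_1/zM_0=W_1'/zW_0'$. Hence on both sides
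\[
S(1)=\sum_{W'\in\mathcal D}\epsilon(W').
\]
On the split side, rotation replaces $\ell(J_1/J_0)$ by $m-\ell(J_1/J_0)$, so it preserves $\epsilon$ because $m$ is even. Thus $2S(1)$ is the sum of $\epsilon$ over the lattices modulo $y^{\Z}$. By \eqref{eq:domain}, it equals $v_L(y)N_f$ on the inert side and $v_L(y)\Omega_f(-1)$ on the split side.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:limit}]
We will use twice that
\begin{equation}\label{eq:ext}
\#\Ext^1_C(N',N)=\#\Hom_C(N',N)
\end{equation}
for finite $C$-modules. For a surjection $\xi:\Lambda\to M$, let $U_\xi$ be the kernel of $\Lambda/z\Lambda\to M/zM$. It is finite for almost every $\Lambda$, and
\[
\chi(\Lambda/z\Lambda)=\chi(M/zM)\,\chi(U_\xi).
\]

We first compute the moments of $U_\xi$. Fix a finite $C$-module $N$. For each class $e\in\Ext^1_C(M/zM,N)$, let $N_e$ be the corresponding extension, and let $M_e=M\times_{M/zM}N_e$. A lift $\Lambda\to M_e$ of $\xi$ is the same as a map $\Lambda/z\Lambda\to N_e$ over $M/zM$, and it restricts to a map $U_\xi\to N$. The lift is surjective exactly when this restriction is, because $\ker\xi$ maps onto $U_\xi$. Each map $U_\xi\to N$ arises from exactly one class $e$, its pushout, and from $\#\Hom_C(M/zM,N)$ lifts. Therefore
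\begin{equation}\label{eq:average}
\int\sum_\xi\#\Sur_C(U_\xi,N)\,d\nu_k=\frac1{\#\Hom_C(M/zM,N)}\sum_ew_k(M_e).
\end{equation}
By \eqref{eq:ext}, the right side is an average of moments. By Lemma~\ref{lem:moments}, it is bounded uniformly in $k$ and $N$, and it tends to $c_\infty$.

Next let $\mu(S)$ be the M\"obius function of the lattice of submodules of a finite $C$-module $S$. It vanishes unless $S$ is semisimple. It is multiplicative over the factors of $C$, and it equals $(-1)^r\tilde q^{\binom r2}$ on an $r$-dimensional vector space over a residue field of size $\tilde q$. M\"obius inversion gives
\[
\chi(U)=\sum_N\frac{\#\Sur_C(U,N)}{\#\Aut N}\sum_{S\subset N}\mu(S)\,\chi(N/S),
\]
where $N$ runs over isomorphism classes. Counting extensions and using \eqref{eq:ext}, we find
\[
\sum_N\frac1{\#\Aut N}\sum_{S\subset N}\mu(S)\,\chi(N/S)
=\Bigl(\sum_S\frac{\mu(S)}{\#\Aut S}\Bigr)\Bigl(\sum_{N'}\frac{\chi(N')}{\#\Aut N'}\Bigr).
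\]
The first factor on the right is the product, over the residue fields of $C$, of
\[
\sum_{r\geq0}\frac{(-1)^r}{(\tilde q-1)\cdots(\tilde q^r-1)}=\prod_{i\geq1}(1-\tilde q^{-i})\neq0 .
\]
The second has constant term one, and each of its coefficients is a finite sum. The same calculation with absolute values shows that each coefficient of $T$ converges absolutely. We may therefore pass to the limit using \eqref{eq:average} and dominated convergence. This proves the proposition, with $\Pi(T)$ equal to $c_\infty$ times the product of the two factors.
\end{proof}

\section{The arithmetic fundamental lemma}

In this section we deduce Theorem B from Theorem A by counting in rank exactly $n$. From now on $f$ is irreducible of degree $n$, and $m=m(f)$ is odd. We work on the split side, and $W$ is the standard lattice.

\subsection{Signed moments}

A lattice containing $W$ is a pair $R\subset J_0\subset J_1$ with $yJ_1\subset J_0$. Put
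\[
M=M_0\oplus M_1,\qquad M_i=J_i/R,\qquad r_i=\dim_\kappa M_i[\varpi].
\]
Since $m>0$, the local ring $R$ has residue field $\kappa$. So $\varpi^{-1}R/R$ is a cyclic module over $\kappa[w]$ with exactly one submodule of each dimension $0,\dots,n$. The spaces $M_i[\varpi]$ are two of these submodules, and their quotient is killed by the quadratic polynomial $y$. We define
\[
j=n-r_0,\qquad d=r_1-r_0\in\{0,1,2\}.
\]

\begin{prop}\label{prop:signed}
There are numbers $\gamma(j,d)$, independent of $(J_0,J_1)$, such that
\[
\int\epsilon(\Lambda)\,\#\Sur_B(\Lambda,M)\,d\nu_n=(-1)^{\ell(J_1/J_0)}\gamma(j,d).
\]
They satisfy $\gamma(0,0)=1$, and $\gamma(j,1)=\gamma(j,0)$ for $j\geq1$.
\end{prop}

We postpone the proof to Section~\ref{sec:comp}.

\subsection{Proof of Theorem B}

By Theorem~\ref{thm:li}, Lemma~\ref{lem:weyl} and Theorem A, we have
\begin{equation}\label{eq:even}
\len(Z_1\cap Z_2)=\int_{m(P_\Lambda)\text{ even}}\epsilon(\Lambda)\,|\Res(f,P_\Lambda)|^{-1}\,d\nu_n ,
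\end{equation}
now on the split side. The integrand is bounded. Indeed, for monic $P$ of degree $n$ the resultant vanishes only at $P=f$, and $m(P)$ is odd in a neighborhood of $f$.

The restriction on $m(P_\Lambda)$ can be removed once we introduce a degree variable. For $0<t<1$, define
\[
\Phi_t(\Lambda)=\sum_{\xi\in\Hom_B(\Lambda,V/W)}t^{\ell(\xi(\Lambda_1))} .
\]
By Proposition~\ref{prop:res}, this increases to $|\Res(f,P_\Lambda)|^{-1}$ as $t\to1$. It is integrable by Lemma~\ref{lem:moments}, since the number of pairs $(J_0,J_1)$ with a given value of $\ell(J_1/R)$ is bounded.

We saw in the proof of Proposition~\ref{prop:res} that $\xi$ is the same thing as an $O[w]$-linear map $\Lambda_1\to L/R$. So $\Phi_t(\Lambda)$ depends only on the $O[w]$-module $\Lambda_1$. If $\Lambda_1$ is fixed, the sum of $\epsilon(\Lambda)$ over all choices of $\Lambda_0$ is $H_{\Lambda_1/y\Lambda_1}(-1)$, which vanishes when $m(P_\Lambda)$ is odd. By Lemma~\ref{lem:weyl}, the integral of $\epsilon\Phi_t$ over the odd locus is zero. Combining this with \eqref{eq:even} and Proposition~\ref{prop:signed}, we obtain
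\begin{equation}\label{eq:regularized}
\len(Z_1\cap Z_2)=\lim_{t\to1}\ \sum_{J_0\supset R}t^{\ell(J_0/R)}\sum_{J_0\subset J_1\subset y^{-1}J_0}(-t)^{\ell(J_1/J_0)}\,\gamma(j,d).
\end{equation}

Let $\mathcal E$ be the set of $R$-lattices which contain $R$ but not $\varpi^{-1}R$. It is a fundamental domain for $\varpi^{\Z}$, and so it is finite. The terms of \eqref{eq:regularized} with $j\geq1$ are those with $J_0\in\mathcal E$. We claim that for each such $J_0$, the inner sum vanishes at $t=1$.

Since $\gamma(j,1)=\gamma(j,0)$, that inner sum is
\[
\gamma(j,0)\,H_{y^{-1}J_0/J_0}(-1)+\bigl(\gamma(j,2)-\gamma(j,0)\bigr)\sum_{J_1:\,d=2}(-1)^{\ell(J_1/J_0)},
\]
where the second term is absent if no $J_1$ has $d=2$. The first term vanishes by \eqref{eq:odd}. For the second, let $U/R$ be the submodule of $\varpi^{-1}R/R$ of dimension $r_0+2$. The condition $d=2$ says that $J_1$ contains $J_0+U$, in which $J_0$ has colength two. So these $J_1$ correspond to the submodules of $y^{-1}J_0/(J_0+U)$. This module has odd length $m-2$, so the second term also vanishes by \eqref{eq:odd}. The claim follows.

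The remaining terms have $j=d=0$, and $J_0=\varpi^{-i}J$ for a unique $J\in\mathcal E$ and $i\geq1$. Summing over $i$, we get
\[
\len(Z_1\cap Z_2)=\lim_{t\to1}\frac{t^n}{1-t^n}\sum_{J\in\mathcal E}t^{\ell(J/R)}H_{J/yJ}(-t)
=\frac1n\sum_{J\in\mathcal E}H'_{J/yJ}(-1),
\]
where the last step uses $H_{J/yJ}(-1)=0$ once more. By \eqref{eq:omega} and \eqref{eq:domain}, the last sum is $v_L(\varpi)\,\Omega_f'(-1)$. Since $n=v_L(\varpi)\,d_L$, this proves Theorem B. \qed

\subsection{Computations}
\label{sec:comp}

It remains to prove Proposition~\ref{prop:signed}. Here $K=O_3$, and $\p$ runs over its one or two maximal ideals. We identify an $O$-linear map $\iota:O^j\to K^j$ with a matrix in $M_j(K)$, and put
\[
\eta(\iota)=(-1)^{\val N_{E_3/F}\det\iota}.
\]
This sign is unchanged by left multiplication by $GL_j(K)$. It is also unchanged by right multiplication by $GL_j(F)$, because the norm of an element of $F$ is a square. For a $K$-submodule $S\subset(K/\varpi)^j$, define
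\[
e(S)=\int\eta(\iota)\,d\iota,
\]
where the integral is over those $\iota$ which induce an injection $\kappa^j\to(K/\varpi)^j/S$. If $S$ is cyclic, then $e(S)$ depends only on $j$ and the isomorphism class of $S$, since $GL_j(K)$ is transitive on such submodules.

\begin{lem}\label{lem:reduce}
With $M$ and $j$ as above, let $S$ be the cyclic $K$-module $M_1[\varpi]/M_0[\varpi]$ of dimension $d$, embedded in $(K/\varpi)^j$. Then
\[
\int\epsilon(\Lambda)\,\#\Sur_B(\Lambda,M)\,d\nu_n
=(-1)^{\ell(J_1/J_0)}\,\frac{e(S)}{(Q)_j\prod_\p(Q)_{j-\dim S[\p]}} .
\]
\end{lem}

\begin{proof}
By \eqref{eq:relations}, the $K$-span of $M_0$ is $M'=M_0\oplus zM_0$. Since $z$ is injective on $M_0$, we have $M'\cong K\otimes M_0$. The quotient $M/M'$ is $J_1/J_0$, and $\omega$ acts on it as $w$ or as $\omega+\bar\omega-w$. Hence
\[
S=M[\varpi]/M'[\varpi]
\]
is a cyclic $K$-module. The module $M'[\varpi]$ is free of rank $r_0$ over the self-injective ring $K/\varpi$, so it is a direct summand of $M[\varpi]$. Thus
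\[
\dim M/\p M=\dim M[\p]=r_0+\dim S[\p].
\]

An element of $G_n$ is a pair of maps $\iota_0,\iota_1:O^n\to\Lambda=K^n$ whose sum is an isomorphism. Since $K\Lambda_0=\Lambda_0\oplus z\Lambda_0$, we have $\epsilon(\Lambda)=\eta(\iota_0)$. A $B$-linear surjection onto $M$ is a $K$-linear surjection $\xi:\Lambda\to M$ with $\xi\iota_i(O^n)\subset M_i$. The number of $K$-linear surjections, divided by $\vol GL_n(A)\vol GL_n(K)$, is
\begin{equation}\label{eq:factor1}
\frac{|M|^n}{(Q)_n^2\prod_\p(Q)_{j-\dim S[\p]}} .
\end{equation}

Fix $\xi$, and let $\mathcal K$ be its kernel. The map $\iota_0$ must be injective modulo $\varpi$, and $\xi\iota_0$ must have image $M_0$. Given such an $\iota_0$, the submodule $\xi^{-1}(M_1)$ has index $|M_0|$ in $\Lambda$, and it maps onto $\Lambda/\iota_0(O^n)\cong O^n$. So the admissible maps $\iota_1$ have volume
\begin{equation}\label{eq:factor2}
|M_0|^{-n}(Q)_n .
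\end{equation}
The maps $\iota_0$ with $\xi\iota_0(O^n)=M_0$ have volume
\begin{equation}\label{eq:factor3}
|M_1|^{-n}(Q)_n/(Q)_j .
\end{equation}
It remains to find the mean, over these maps, of $\eta(\iota_0)$ times the indicator function of injectivity modulo $\varpi$.

Using the action of $GL_n(O)$, we may assume that the first $r_0$ columns of $\iota_0$ lift a minimal generating set of $M_0$, and that the other $j$ columns are uniformly distributed in $\mathcal K$. Fix the first $r_0$ columns, let $U$ be their $K$-span, and put $\Lambda'=\xi^{-1}(M')$. These columns map to a basis of $M'/\varpi M'$ over $K/\varpi$. Therefore $U$ is a free direct summand of $\Lambda'$, and
\[
\Lambda'=U+\mathcal K,\qquad \mathcal K\cap U\subset\varpi U .
\]
The last $j$ columns now define a uniformly distributed map $\iota$ from $O^j$ to
\[
\Lambda'/U=\mathcal K/(\mathcal K\cap U)\cong K^j ,
\]
and $\eta(\iota_0)=(-1)^{\ell(\Lambda/\Lambda')}\eta(\iota)=(-1)^{\ell(J_1/J_0)}\eta(\iota)$.

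The first $r_0$ columns are independent in $M/\varpi M$, where the others vanish. So $\iota_0$ is injective modulo $\varpi$ exactly when the last $j$ columns are independent in $\mathcal K/(\mathcal K\cap\varpi\Lambda)$. This space is the quotient of $(K/\varpi)^j$ by
\[
\frac{\mathcal K\cap\varpi\Lambda}{\varpi\mathcal K+(\mathcal K\cap U)}
=\frac{\mathcal K\cap\varpi\Lambda}{\mathcal K\cap\varpi\Lambda'}
\cong\frac{M[\varpi]}{M'[\varpi]}=S .
\]
The required mean is therefore $(-1)^{\ell(J_1/J_0)}e(S)$. Multiplying by \eqref{eq:factor1}, \eqref{eq:factor2} and \eqref{eq:factor3} gives the formula.
\end{proof}

\begin{lem}\label{lem:simple}
If $j\geq1$ and $S$ is simple, then $e(0)=(1-Q^j)\,e(S)$.
\end{lem}

\begin{proof}
A random map $O^a\to O^b$ with $a\leq b$ is injective modulo $\varpi$ with probability $(Q)_b/(Q)_{b-a}$. This event is independent of the $F$-span of the image, because the distribution of the span is $GL_b(O)$-invariant both with and without the condition. Let $I$ be the integral of $\eta$ over all of $M_j(K)$. Since $\eta(\iota)$ depends only on the span, we get
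\[
e(0)=\frac{(Q)_{2j}}{(Q)_j}\,I .
\]

The difference $e(0)-e(S)$ is the integral of $\eta$ over the maps which are injective modulo $\varpi$ and whose reduction has image containing the line $S$. Choose $\rho\in K$ which generates a maximal ideal and satisfies $S\subset\rho K^j/\varpi K^j$. Each map in question sends exactly one of the $q^j-1$ nonzero vectors of $\kappa^j$ to a fixed generator of $S$. The group $GL_j(O)$ is transitive on these vectors, and $GL_j(K)$ is transitive on the $q^j-1$ nonzero vectors of $\rho K^j/\varpi K^j$. So $e(0)-e(S)$ is also the integral of $\eta$ over the maps which are injective modulo $\varpi$ and whose first column lies in $\rho K^j\setminus\varpi K^j$.

Fix the first column $v$. The others define a random map $O^{j-1}\to K^j/Ov\cong O^{2j-1}$, and $\eta$ depends only on the span of its image. We may therefore drop the injectivity condition, at the cost of a factor $(Q)_{2j-1}/(Q)_j$. By scaling the first column, the integral of $\eta$ over $v\in\rho K^j$ is $-Q^jI$, and the integral over $v\in\varpi K^j$ is $Q^{2j}I$. Hence
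\[
e(0)-e(S)=-\frac{(Q)_{2j-1}}{(Q)_j}\,(Q^j+Q^{2j})\,I=-\frac{Q^j}{1-Q^j}\,e(0),
\]
which is the required identity.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:signed}]
For fixed $f$, the module $S$ is cyclic and is supported at a fixed maximal ideal of $K$, so its isomorphism class is determined by $d$. Lemma~\ref{lem:reduce} therefore defines $\gamma(j,d)$, and it gives $\gamma(0,0)=1$. In passing from $d=0$ to $d=1$, the denominator in that lemma is divided by $1-Q^j$. By Lemma~\ref{lem:simple}, so is the numerator. Thus $\gamma(j,1)=\gamma(j,0)$.
\end{proof}

\end{document}
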